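# Twisted Yangian R-matrices and convergence of form factor series

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the form factor series of two-point functions converge in the repulsive sine-Gordon model, in the $SU(2)$-invariant Thirring model, and for the basic fields of the $O(3)$ sigma model. The S-matrix is written as a twist of an R-matrix with monotone phases, such as Drinfeld's R-matrix for the Yangian of $sl(2)$ or $o(N)$. Undoing the twist gives a bound on the $n$-particle form factor which is Gaussian in $n$ and uses only the bootstrap axioms.

## 1. Introduction

The exact S-matrices of the sine-Gordon and $O(N)$ sigma models were found in the 1970s, see [ZZ]. The form factor bootstrap [KW], [Sm1] expresses the correlation functions of such models as series of multiple integrals. Whether these series converge is a long-standing question. Apart from free fermions and an unpublished estimate of Smirnov for the Lee–Yang model, the first answer was given by Kozlowski [K] for the sinh-Gordon model, whose S-matrix is scalar. He pointed to the sine-Gordon model as a next case; its form factors are studied further in [KoS]. To our knowledge, convergence has not been proved for any interacting model with non-diagonal scattering. The operator-algebraic method of [L], [AL] bypasses these series. Here we prove convergence for the standard non-diagonal models without bound states.

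Let $H$ be a finite-dimensional Hilbert space and $P$ the permutation of $H\otimes H$. An operator $A$ on $H\otimes H$, acting in the factors $l,l+1$ of $H^{\otimes n}$, is denoted by $A_l$. For real rapidities we put $\theta_{ij}=\theta_i-\theta_j$ and $L=2+\max_j|\theta_j|$. The strip $0\le \operatorname{Im}z\le2\pi$ is denoted by $\Sigma$.

**Definition.** An *S-matrix* is a smooth function $S:\mathbb R\to U(H\otimes H)$ which solves the Yang–Baxter equation (YBE) in braid form and satisfies $S(\theta)S(-\theta)=1$, $S(0)=-1$.

**Definition.** Continuous functions $f_n:\mathbb R^n\to H^{\otimes n}$, $n\ge0$, form a *local sequence* if (F1), (F2) hold for all $n$ and (F3)–(F5) hold for all large $n$.

(F1) $f_n(\dots,\theta_l,\theta_{l+1},\dots)=S_l(\theta_{l+1}-\theta_l)f_n(\dots,\theta_{l+1},\theta_l,\dots)$.

(F2) $\|f_n(\theta)\|\le e^{C_nL}$ for some constant $C_n$.

(F3) For distinct real $\theta_1,\dots,\theta_{n-1}$, the function $f_n(\theta_1,\dots,\theta_{n-1},z)$ is meromorphic near $\Sigma$. Its singularities in $\Sigma$ are at most simple poles at $\theta_l+i\pi$, and
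$$\operatorname{res}_{z=\theta_{n-1}+i\pi}f_n=(1-Y)\big(f_{n-2}(\theta_1,\dots,\theta_{n-2})\otimes\mathbf c\big).$$
Here $\mathbf c\in H\otimes H$ is fixed and $Y=Y(\theta)$ is unitary.

(F4) $f_n(\theta_1,\dots,\theta_{n-1},x+2\pi i)=U_nf_n(x,\theta_1,\dots,\theta_{n-1})$ with a constant unitary $U_n$.

(F5) There is $\kappa\ge0$, independent of $n$, such that $f_n(\theta_1,\dots,\theta_{n-1},z)=O(e^{\kappa|\operatorname{Re}z|})$ as $z\to\infty$ in $\Sigma$, the $\theta_l$ being fixed.

The sequence is *subexponential* if (F5) holds for every $\kappa>0$.

Conditions (F1), (F3), (F4) follow from Smirnov's axioms [Sm1] for a model without bound states. There $\mathbf c$ is the charge conjugation vector, $Y$ is a product of S-matrices at real arguments, and $U_n$ is a cyclic permutation, possibly with phases. Condition (F2) says that each $f_n$ is polynomially bounded in the energy. Condition (F5) is the one-variable form of the growth condition in Smirnov's locality theorem. Nothing is assumed about the dependence on $n$ of $C_n$ or of the implied constant in (F5).

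Take the particle mass to be 1. The two-point function of the field and its adjoint at Euclidean distance $r>0$ is
$$\sum_{n\ge0}W_n(r),\qquad W_n(r)=\frac1{(2\pi)^nn!}\int_{\mathbb R^n}\|f_n(\theta)\|^2e^{-r\sum_j\cosh\theta_j}\,d^n\theta .\tag{1}$$
Mixed two-point functions reduce to (1) by the Cauchy–Schwarz inequality. Let $\nu(\mathcal E)$ be the sum obtained from (1) by replacing the exponential with the indicator of $\sum_j\cosh\theta_j\le\mathcal E$. It is the mass of the spectral measure up to energy $\mathcal E$.

The closest earlier result is the following.

**Theorem 1** ([K]). For the sinh-Gordon form factors built from $p$-functions bounded by $C_1^n\prod_je^{C_2|\theta_j|^s}$, the $n$-th term of the spacelike two-point series is at most $\exp(-cn^2/\log^3n)$ for large $n$.

Its proof starts from explicit formulas. For non-diagonal $S$ the known formulas involve large cancellations, and we shall not estimate them. We use instead a factorization of the S-matrix which resembles the twisting of Yangian R-matrices due to Stolin and Kulish.

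**Theorem 2** ([D], [SK]). Let $\mathcal R(u)$ be Drinfeld's R-matrix of the Yangian $Y(g)$, and let $F\in U(g)^{\otimes2}[[h]]$ be a Drinfeld twist.

1) $(F^{21})^{-1}\mathcal R(u)F$ is again a unitary solution of YBE.

2) In the vector representations of $sl(N)$ and $o(N)$, the matrix $\mathcal R(u)$ is proportional to
$$u+P\qquad\text{and}\qquad u+P-\frac{u}{u+(N-2)/2}\,K$$
respectively, where $K$ is the partial transpose of $P$.

Our factorization has a similar form, with a scalar twist which depends on the spectral parameter. This twist is a minimal form factor in the sense of [KW]. It is known that dividing by it turns the axioms into difference equations with the Yangian R-matrix [Sm2]. Recovering a form factor from its residues in one rapidity is also familiar, see [BN], and the comparison with a repulsive gas comes from [K]. The new points are that the untwisted equation obeys a maximum principle, and that a suitable choice of the moving rapidity makes the resulting recursion close.

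## 2. Untwisting of form factors

Below, $C$ and $c$ denote positive constants which may change from line to line. They never depend on $n$ or on the rapidities.

Let $k:[0,\infty)\to\mathbb R$ be Lipschitz, with $|k(\omega)|\le Ce^{-\alpha\omega}$ for some $0<\alpha\le1$. Put $\mu=(1-k(0))/2$ and
$$F(z)=-i\sinh\frac z2\,\exp\Big(-\int_0^\infty k(\omega)\frac{1-\cos\omega(z-i\pi)}{\omega\sinh\pi\omega}\,d\omega\Big).$$
This function is holomorphic near $\Sigma$. Its only zeros in $\Sigma$ are simple ones at $0$ and $2\pi i$. For real $\theta$, the function $F(\theta+i\pi)$ is positive and even, and $F(i\pi)=1$. Substitution gives
$$F(\theta+2\pi i)=F(-\theta),\qquad \frac{F(\theta)}{F(-\theta)}=-\exp\Big(2i\int_0^\infty k(\omega)\frac{\sin\omega\theta}{\omega}\,d\omega\Big),\tag{2}$$
$$\log\frac{F(\theta+i\pi)}{|F(\theta)|}=\log\coth\frac{|\theta|}2-\int_0^\infty k(\omega)\frac{\tanh(\pi\omega/2)}{\omega}\cos\omega\theta\,d\omega .\tag{3}$$
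Moreover, for $x+iy\in\Sigma$ with $|x|\ge1$ or $y=\pi$,
$$\log|F(x+iy)|=\mu|x|+O(\log(2+|x|)).\tag{4}$$
Indeed, replacing $y$ by $\pi$ changes the real part of the integral by $O(1)$. Then (4) follows from $|k(\omega)-k(0)|\le C\omega$ and
$$\int_0^\infty\frac{1-\cos\omega x}{\omega\sinh\pi\omega}\,d\omega=\log\cosh\frac x2 .$$

**Definition.** An S-matrix is a *monotone twist with symbol $k$* if
$$S(\theta)=F(-\theta)^{-1}R(\theta)F(\theta),\qquad q(\theta):=iR(\theta)^*R'(\theta)\ge0\quad(\theta\in\mathbb R).$$

By (2), $R$ is unitary. For real $\theta_1,\dots,\theta_{n-1},x$ consider the untwisted monodromy
$$T(x)=R_1(\theta_1-x)\cdots R_{n-1}(\theta_{n-1}-x).$$
If $Q_l$ is the product of the factors with indices greater than $l$, then
$$\Lambda(x):=-iT(x)^*T'(x)=\sum_{l<n}Q_l^*\,q_l(\theta_l-x)\,Q_l\ \ge0 .\tag{5}$$
This positivity allows a solution of the difference equation to be estimated by its residues.

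**Lemma.** Let $T(x)$, $x\in\mathbb R$, be any smooth family of unitary matrices with $\Lambda=-iT^*T'\ge0$. Let $g$ be a vector function, meromorphic near $\Sigma$, and let $X\ge1$. Assume that:

(i) $g(x+2\pi i)=T(x)g(x)$ for real $x$;

(ii) the singularities of $g$ in $\Sigma$ are at most simple poles at a nonempty finite set of points $\theta_l+i\pi$, $\theta_l\in\mathbb R$, with residues $\rho_l$;

(iii) $g(z)=O(e^{\varepsilon|\operatorname{Re}z|})$ at infinity for every $\varepsilon>0$;

(iv) for each $l$ there is a unit interval $I_l\subset[\theta_l-X,\theta_l+X]$ on which $\langle g,\Lambda g\rangle\ge X^{-1}\|g\|^2$.

Then $\sup_{x\in\mathbb R}\|g(x)\|\le CX\sum_l\|\rho_l\|$ with an absolute constant $C$.

**Proof.** We may assume $g\not\equiv0$. Write $z=x+iy$. By (i), $\|g\|$ is continuous on the cylinder $\mathbb C/2\pi i\mathbb Z$ away from the poles. Call the line $y=0$ the seam. Since $\partial_y\|g\|=\operatorname{Re}\langle g,ig'\rangle/\|g\|$, differentiation of (i) gives
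$$\partial_y\|g\|\big|_{y=0}-\partial_y\|g\|\big|_{y=2\pi}=\frac{\langle g,\Lambda g\rangle}{\|g\|}\ge0 .$$
Hence $\|g\|$ and $\log\|g\|$ are subharmonic away from the poles, including on the seam. (At the isolated zeros of $g$ the mean value inequality is trivial.) By (iii), the maximum principle applies to $\log\|g\|-\varepsilon|x|$ on each end of the cylinder. Letting $\varepsilon\to0$, we see that $g$ is bounded at both ends.

Next we remove the poles. On the band $|y-\pi|\le2$ put
$$p(z)=\sum_l\frac{\rho_l}{\sinh(z-\theta_l-i\pi)},\qquad m(x)=\sum_l\frac{\|\rho_l\|}{\cosh(x-\theta_l)},$$
$$h=\|g-p\|+\big(5-2(y-\pi)^2\big)m(x).$$
The function $g-p$ is holomorphic on the band and $|m''|\le m$, so $\Delta h\ge-9m$. For $1\le|y-\pi|\le2$ we have $\|p\|\le\sqrt2\,m$. Thus $h>\|g\|$ on $|y-\pi|=1$ and $h<\|g\|$ on $|y-\pi|=2$, unless all $\rho_l$ vanish and $h=\|g\|$.

Define $w=h$ for $|y-\pi|\le1$, $w=\max(h,\|g\|)$ for $1\le|y-\pi|\le2$, and $w=\|g\|$ elsewhere. Then $w$ is bounded and continuous on the cylinder. Let $\sigma_I$ denote length measure on a subset $I$ of the seam, and take $I=\bigcup_lI_l$. By (iv),
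$$\Delta w\ge-9m\,dx\,dy+X^{-1}w\,\sigma_I .$$

The Laplacian of the cylinder has the fundamental solution
$$G(z)=\frac{|x|}{4\pi}+\frac1{2\pi}\log\big|1-e^{-|x|+iy}\big|.$$
Let $\beta_l$ be the convolution of $G$ with the measure
$$\frac{9\,dx\,dy}{\cosh(x-\theta_l)}-18\pi^2\sigma_{I_l}.$$
This measure has total mass zero, and its first absolute moment about $x=\theta_l$ is $O(X)$. The second term of $G$ is integrable on horizontal lines, uniformly in $y$. Therefore $\beta_l$ is continuous and $|\beta_l|\le CX$. With $b=\sum_l\|\rho_l\|$ and $\beta=\sum_l\|\rho_l\|\beta_l$ we obtain
$$\Delta(w+\beta)\ge(X^{-1}w-18\pi^2b)\,\sigma_I .$$

Put $w_0=18\pi^2Xb+\sup|\beta|$. The function $w+\beta$ is subharmonic where it exceeds $w_0$. So $\max(w+\beta,w_0)$ is bounded and subharmonic on the cylinder, hence constant. If this constant exceeded $w_0$, the constant function $w+\beta$ would have a strictly positive Laplacian on $I$. Consequently $w\le w_0+\sup|\beta|\le CXb$. ∎

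We can now state our main theorem.

**Theorem 3.** Let $S$ be a monotone twist with symbol $k$, and let $(f_n)$ be a local sequence for $S$.

1) If $\sup k<1$, then for all $n$ and all $\theta\in\mathbb R^n$
$$\|f_n(\theta)\|\le\exp\big(CL-cn^2/L\big).$$

2) Let $k\le1$, $k(0)=1$ and $1-k(\omega)\ge c\omega$ on $[0,1]$, and let $(f_n)$ be subexponential. Suppose that for large $n$, any $\ell\ge2$ and distinct $\theta_1,\dots,\theta_{n-1}\in[-\ell,\ell]$, the vector $f=f_n(\theta_1,\dots,\theta_{n-1},x)$ satisfies
$$\langle f,\Lambda(x)f\rangle\ge X^{-1}\|f\|^2,\qquad X=(n\ell)^C,\tag{6}$$
for $x$ in some unit interval in $[-X,X]$. Then
$$\|f_n(\theta)\|\le\exp\big(CL^3-cn^2/L^2\big).$$

3) In both cases the series (1) converges for every $r>0$. More precisely, for $n\ge n(r)$ and $\mathcal E\ge2$,
$$W_n(r)\le e^{-cn^2/\log n},\qquad \nu(\mathcal E)\le\mathcal E^C\qquad\text{in case 1)},$$
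$$W_n(r)\le e^{-cn^2/\log^2 n},\qquad \nu(\mathcal E)\le e^{C\log^3\mathcal E}\qquad\text{in case 2)}.$$

**Proof.** In case 1) we first replace $k$ by $k+\varepsilon e^{-\omega}$, with $\varepsilon>0$ so small that $\sup k<1$ still holds. By (2) this adds $2\varepsilon/(1+\theta^2)$ to $q$. Hence $\Lambda(x)\ge\varepsilon$ whenever $|x-\theta_l|\le1$ for some $l$.

By (F1), $\|f_n\|$ is symmetric. Since $S(0)=-1$, it vanishes when two rapidities coincide. So we consider a set $\Theta$ of $n$ distinct points of $[-L,L]$, write $\|f(\Theta)\|$, and put $\Theta_{ij}=\Theta\setminus\{\theta_i,\theta_j\}$. The number $L$ is kept fixed when points are removed. Let $n\ge n_0$, where $n_0$ is a large constant.

*The recursion.* Call $s\in\mathbb R$ admissible if $|s|<\mu(n-1)-\kappa$ in case 1), and if $s=0$ in case 2). For admissible $s$ consider the untwisted form factor
$$g(z)=e^{sz}f_n(\theta_1,\dots,\theta_{n-1},z)\prod_{l<n}F(z-\theta_l)^{-1}.$$
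It is regular at $\theta_l$ and $\theta_l+2\pi i$, because $f_n$ vanishes there. From (F4), (F1) and (2),
$$g(x+2\pi i)=e^{2\pi is}U_nT(x)g(x).$$
The constant unitary factor does not change $\Lambda$. Condition (iii) of the Lemma follows from (F5) and (4). Condition (iv) holds with $X\le C$ in case 1), and with $X\le(nL)^C$ in case 2).

By (F1) and (F3), the residue of $f_n$ at $\theta_l+i\pi$ has norm at most $2\|\mathbf c\|\,\|f(\Theta_{ln})\|$. We apply the Lemma at $x=\theta_n$. Any point of $\Theta$ can be numbered last, so for every $j$ and every admissible $s$
$$\|f(\Theta)\|\le A\sum_{i\ne j}e^{s\theta_{ij}}\,\frac{\prod_{l\ne j}|F(\theta_{jl})|}{\prod_{l\ne i,j}F(\theta_{il}+i\pi)}\,\|f(\Theta_{ij})\| .\tag{7}$$
Here $A\le C$ in case 1) and $A\le(nL)^C$ in case 2).

*The pair potential.* For $0\le\delta\le1$ put
$$t_\delta(\omega)=\frac{\sinh((\pi/2-\delta)\omega)}{\omega\cosh(\pi\omega/2)} .$$
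Then $0\le t_0-t_\delta\le\delta$ and $t_\delta(\omega)\ge e^{-\delta\omega}/(2+2\omega)$. For $\delta>0$ a standard integral gives
$$0<\int_0^\infty t_\delta(\omega)\cos\omega\theta\,d\omega=\frac12\log\frac{\cosh\theta+\cos\delta}{\cosh\theta-\cos\delta}\le\log\coth\frac{|\theta|}2 .$$
Fix $\delta\in(0,1]$, to be chosen later, and define
$$\hat v=t_\delta-kt_0-\delta e^{-\omega},\qquad v(\theta)=\frac12\int_0^\infty\hat v(\omega)\cos\omega\theta\,d\omega .$$
With constants independent of $\delta$,
$$-C\le v\le C+\log(1/\delta),\qquad \hat v\ge(1-k)t_\delta-C\delta e^{-\alpha\omega}.\tag{8}$$
The energy of $\Theta$ is
$$E(\Theta)=\sum_{j<l}v(\theta_{jl})=\frac14\int_0^\infty\hat v(\omega)\Big|\sum_le^{i\omega\theta_l}\Big|^2d\omega-\frac n2v(0).\tag{9}$$
For $0\le\omega\le1/L$ the exponential sum here has modulus at least $n/2$.

Let $\varphi(\theta)=\log F(\theta+i\pi)-v(\theta)-\delta/(1+\theta^2)$. By (3), $|F(\theta)|\le e^{\varphi(\theta)-v(\theta)}$. Put
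$$\Phi_i=\sum_{l\ne i}\varphi(\theta_{il}),\qquad B_i=\sum_{l\ne i}\frac1{1+\theta_{il}^2},\qquad M(\Theta)=e^{E(\Theta)}\|f(\Theta)\| .$$
The fraction in (7) is at most
$$F(\theta_{ij}+i\pi)\exp\Big(\Phi_j-\Phi_i-\delta B_i-\sum_{l\ne j}v(\theta_{jl})-\sum_{l\ne i}v(\theta_{il})\Big).$$
The two sums add up to $E(\Theta)-E(\Theta_{ij})+v(\theta_{ij})$. Using (4) and $v\ge-C$, we get
$$M(\Theta)\le CA\sum_{i\ne j}(1+|\theta_{ij}|)^C\,e^{\Phi_j-\Phi_i+s\theta_{ij}+\mu|\theta_{ij}|-\delta B_i}\,M(\Theta_{ij}).\tag{10}$$
For sets with fewer than $n_0$ points, (F2) and (8) give
$$M\le\delta^{-C}e^{CL}.\tag{11}$$
It remains to choose $\delta$, $s$ and $j$. We begin with the simpler case.

2) Take $\delta=1/n$ and keep this value throughout the iteration. Here $s=\mu=0$. At each step choose $j$ with the smallest $\Phi_j$. Then (10) gives $M(\Theta)\le(nL)^C\max_iM(\Theta_{ij})$. Iterating down to (11), we find
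$$\log M(\Theta)\le CL+Cn\log(nL).$$
By (8) and (9),
$$E(\Theta)\ge cn^2\int_0^{1/L}\omega\,d\omega-C\delta n^2-Cn\log n\ge cn^2/L^2-Cn\log n .$$
Finally $Cn\log(nL)\le\frac c2n^2/L^2+C'L^3$, as one sees by writing $n=L^2x$. This proves 2) for $n\ge n_0$. Smaller $n$ are covered by (F2), here and in case 1).

1) By (8) we can fix $\delta$, independently of $n$, so that $\hat v\ge0$ everywhere and $\hat v\ge c$ on $[0,1]$. Then (9) gives
$$E(\Theta)\ge cn^2/L-Cn .\tag{12}$$

Consider the convex piecewise linear function $\psi(s)=\max_i(s\theta_i-\Phi_i)$. The measure $\psi''$ has fewer than $n$ atoms and total mass at most $2L$. Put
$$t=\frac\mu4\min\Big(1,\frac nL\Big),\qquad\tau=\mu+t,\qquad\eta=2t+\frac{2(\kappa+\mu)}n .$$
For $n_0$ large we have $\eta\le\tau$. Let
$$D(s)=\psi(s+\tau)+\psi(s-\tau)-2\psi(s)=\int(\tau-|s-s'|)_+\,\psi''(ds').$$
The admissible $s$ whose distance from every atom is at least $\tau-\eta$ form a set of measure at least
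$$2\mu(n-1)-2\kappa-2n(\tau-\eta)=n\eta .$$
The integral of $D$ over this set is at most $2L\eta^2$. So there is an admissible $s$ with
$$D(s)\le2L\eta/n\le C+CL/n^2 .$$

Choose $j$ with $\psi(s)=s\theta_j-\Phi_j$. The two numbers $\psi(s\pm\tau)-\psi(s)\mp\tau\theta_j$ are nonnegative and have sum $D(s)$. Each is therefore at most $D(s)$. Since $(s\pm\tau)\theta_i-\Phi_i\le\psi(s\pm\tau)$, we obtain for all $i$
$$\Phi_j-\Phi_i+s\theta_{ij}+\mu|\theta_{ij}|\le D(s)-t|\theta_{ij}| .$$
If a unit interval contains $m$ points of $\Theta$, the sum of $e^{-\delta B_i}$ over them is at most $me^{-\delta(m-1)/2}\le C$. Summing (10) over unit intervals, we get
$$M(\Theta)\le C(1+L/n)^Ce^{CL/n^2}\max_{i\ne j}M(\Theta_{ij}).$$
Now $\prod_{m\le n}(1+L/m)\le2^ne^L$ and $\sum m^{-2}<\infty$. Iteration and (11) give $M(\Theta)\le e^{C(n+L)}$. Together with (12) and $Cn\le\frac c2n^2/L+C'L$, this proves 1).

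3) Split the exponential in (1) into two equal factors. The integral of one of them is $C_r^n$. The other is at most $\exp(-re^{L-2}/4)$. For $L>3\log n$ and large $n$, its product with $\|f_n\|^2$ is below $e^{-n^2}$. For $L\le3\log n$ and large $n$, parts 1) and 2) bound $\|f_n\|^2$ by $e^{-cn^2/\log n}$ and $e^{-cn^2/\log^2n}$ respectively. The bounds on $W_n$ follow.

If $\sum_j\cosh\theta_j\le\mathcal E$, then $L\le L_0=2+\log2\mathcal E$. Since $\sum_n(2L_0)^n/n!=e^{2L_0}$, the bounds on $\nu$ follow as well. ∎

The two-point function on Minkowski space is the Fourier transform of the spectral measure. So in case 1) its series converges in the space of tempered distributions, timelike separations included. In case 2) it converges on compactly supported Gevrey test functions.

We turn to the models. The sine-Gordon model with coupling $\beta$ is repulsive for $4\pi<\beta^2\le8\pi$. Put $\xi=\pi\beta^2/(8\pi-\beta^2)$ and $\gamma=\pi/\xi\in[0,1)$. Here $H=\mathbb C^2$ and $S=S_0\check R$, see [ZZ], [Sm1]. The scalar $S_0$ is the ratio in (2) for
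$$k_0(\omega)=\frac{\sinh((\xi-\pi)\omega/2)}{2\sinh(\xi\omega/2)\cosh(\pi\omega/2)} .$$
The matrix $\check R$ fixes $e_\pm\otimes e_\pm$. On $e_+\otimes e_-\pm e_-\otimes e_+$ it has the eigenvalues
$$b_+=\frac{\sinh\frac\gamma2(i\pi+\theta)}{\sinh\frac\gamma2(i\pi-\theta)},\qquad b_-=\frac{\cosh\frac\gamma2(i\pi+\theta)}{\cosh\frac\gamma2(i\pi-\theta)} .$$
For $\xi=\infty$ these formulas are understood as limits. In that case a constant diagonal twist turns $\check R$ into Yang's matrix $(1+uP)/(1+u)$, $u=i\theta/\pi$, and gives the $SU(2)$-invariant Thirring model.

**Corollary 1.** In the repulsive sine-Gordon model and in the $SU(2)$-invariant Thirring model, every local sequence satisfies $\|f_n\|\le\exp(CL-cn^2/L)$. Its two-point series converges for all $r>0$ and defines a tempered distribution on Minkowski space.

**Proof.** Let $\xi<\infty$ and $k_1(\omega)=\sinh\pi\omega/\sinh\xi\omega$. Differentiation and a standard integral give
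$$i\frac{b_+'}{b_+}=\frac{\gamma\sin\pi\gamma}{\cosh\gamma\theta-\cos\pi\gamma}>0,\qquad -i\frac{b_-'}{b_-}=\frac{\gamma\sin\pi\gamma}{\cosh\gamma\theta+\cos\pi\gamma}=2\int_0^\infty k_1(\omega)\cos\omega\theta\,d\omega>0 .$$
Take $k=k_0+k_1$. By (2), $R=\check R/b_-$. Its eigenvalues are $1/b_-$, $b_+/b_-$ and $1$, and its eigenvectors are constant. Hence $q\ge0$. By convexity of $\sinh$, we have $k_0\le(1-\gamma)/2$ and $k_1\le\gamma$, so $\sup k<1$.

For $\xi=\infty$ take $k=k_0=(1+e^{\pi\omega})^{-1}$. The eigenvalues of $R$ are $1$ and $(i\pi+\theta)/(i\pi-\theta)$, and again $q\ge0$. A constant unitary twist only conjugates $q$. Theorem 3 applies in all these cases. ∎

**Remark.** Solutions of the axioms for the currents and the energy-momentum tensor are constructed in [Sm1]; for exponential fields see [KoS]. For convergence alone, the exponent in (F5) may depend on $n$, provided $\kappa_n=o(n)$. Indeed, $s=0$ is then admissible for large $n$. Choosing $j$ with the smallest $\Phi_j$ in (10) costs a factor $ne^{CL}$ at each step. With (12) this gives $\|f_n\|\le\exp(CL^3-cn^2/L)$, which suffices for the bound on $W_n$.

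**Example 1.** Let $H=\mathbb C$, $S=-1$, $k=0$. The Ising form factors satisfy $|f_n|=\prod_{i<j}|\tanh(\theta_{ij}/2)|$ for even $n$. For equally spaced rapidities with step $a$,
$$-\log|f_n|\le\frac na\int_0^\infty\log\coth\frac x2\,dx .$$
Taking $a$ of order $L/n$, we see that the order $n^2/L$ in part 1) of Theorem 3 cannot be improved.

Now let $H=\mathbb C^N$, $N\ge3$, and $\lambda=2\pi/(N-2)$. The S-matrix of the $O(N)$ sigma model [ZZ] is $F(-\theta)^{-1}R(\theta)F(\theta)$ with
$$k(\omega)=\frac{e^{-\pi\omega}+e^{-\lambda\omega}}{1+e^{-\pi\omega}},\qquad R(\theta)=\frac{P}{u+1}\Big(u+P-\frac u{u+(N-2)/2}K\Big),\qquad u=\frac{i\theta}\lambda .$$
Thus $R$ is the $o(N)$ matrix of Theorem 2 in braid form. We say that a local sequence has *finite isospin* if its $O(N)$-transforms span a finite-dimensional space.

**Corollary 2.** In the $O(N)$ sigma model, every subexponential local sequence of finite isospin satisfies $\|f_n\|\le\exp(CL^3-cn^2/L^2)$. Its two-point series converges for all $r>0$.

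**Proof.** The function $1-k=(1-e^{-\lambda\omega})/(1+e^{-\pi\omega})$ has the properties required in part 2) of Theorem 3. On traceless symmetric, antisymmetric and invariant tensors, $R$ has the eigenvalues
$$1,\qquad\frac{i\lambda+\theta}{i\lambda-\theta},\qquad\frac{i\lambda+\theta}{i\lambda-\theta}\cdot\frac{i\pi+\theta}{i\pi-\theta},$$
while $1-P+K$ has the eigenvalues $0,2,N$. Hence
$$q(\theta)\ge\frac{2\lambda}{N(\theta^2+\lambda^2)}(1-P+K)\ge0 .$$

It remains to check (6). Let $|\theta_l|\le\ell$ and $x\in[x_0,x_0+1]$, where $x_0=C_1n^2\ell$ and $C_1$ is large. Since $R(\theta)=P+O(1/|\theta|)$ and all factors are unitary, $Q_l=P_{l+1}\cdots P_{n-1}+O(n/x_0)$. So (5) gives
$$\Lambda(x)\ge cx_0^{-2}\big(J-Cn^2/x_0\big),\qquad J=\sum_{l<n}(1-P^{ln}+K^{ln}),$$
where the superscripts indicate the tensor factors.

The summands of $J$ are nonnegative. Their common kernel is the space $H_n^0$ of traceless symmetric tensors of rank $n$. Also $J=n-1-Z_n+Z_{n-1}$, where $Z_m=\sum_{a<b\le m}(P^{ab}-K^{ab})$ is a shifted Casimir operator. On the component of $H^{\otimes m}$ with highest weight $(\pi_a)$, it acts by
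$$\tfrac12\Big(\sum_a\pi_a(\pi_a+N-2a)-m(N-1)\Big)\in\tfrac12\mathbb Z .$$
Since $Z_n$ and $Z_{n-1}$ commute, $J\ge1/2$ on $(H_n^0)^\perp$.

The representations $H_n^0$ are irreducible and their dimensions tend to infinity. So finite isospin implies $f_n\perp H_n^0$ for large $n$. For $C_1$ large we get $\langle f,\Lambda f\rangle\ge cx_0^{-2}\|f\|^2/4$, which gives (6). ∎

**Example 2.** Let $N=3$, and consider the spin field, the current, the energy-momentum tensor and the topological charge density. Their form factors are known [KiS], [Sm1], [BN]. After a polynomial in the total momentum is factored out, they satisfy the axioms for large $n$ and have the form
$$f_n=p_n(\theta)\prod_{i<j}\chi(\theta_j-\theta_i),\qquad\chi(\theta)=\frac{\theta-i\pi}{\theta(2\pi i-\theta)}\tanh^2\frac\theta2 .$$
Here $p_n$ is a tensor-valued polynomial in the rapidities, apart from a factor $(\theta_2-\theta_1-i\pi)^{-1}$ in the two-particle form factor of the energy-momentum tensor. These sequences therefore satisfy (F2) and are subexponential. Their isospin is 0 or 1, so Corollary 2 applies. The removed factor is at most $(ne^L)^C$ and does not affect the bound. Hence the two-point series of all four fields converge at every distance $r>0$.

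**Remark.** Several questions are not settled here. Bound states produce additional poles in (F3), so the attractive sine-Gordon model is not covered. We have not treated correlation functions of three or more fields. For the sigma models our bound on $\nu$ is weaker than temperedness. Finally, for $N>3$ we have not checked that the integral formulas of [BFK] satisfy the growth hypotheses of Corollary 2.
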